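# Quantum Jacobi-Davidson Method with Polylogarithmic Dependence on Basis Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ground-state energies of interacting electrons are a principal target of fault-tolerant quantum computing. The recent Quantum Jacobi-Davidson (QJD) method reaches such energies in few iterations in simulations, but its convergence argument is local and the cost of its correction step is not bounded. We construct a preconditioned QJD method that provably finds the ground state from any reference state of overlap $\gamma>0$, at a cost that does not involve the norm of the Hamiltonian. For $\eta$ electrons in a periodic cell with separated nuclei and the unsoftened Coulomb interaction, it estimates the ground-state energy to error $\varepsilon$ with $\tilde O(\eta^{5/2}/(\gamma\varepsilon))$ gates. The number $N$ of plane waves enters only polylogarithmically, whereas the best previous bounds grow at least as $N^{1/3}$. In the complete-basis limit, this improves the precision dependence from $\varepsilon^{-4/3}$ to the Heisenberg scaling $\varepsilon^{-1}$. A gapped continuum ground state can be prepared at a cost polylogarithmic in the inverse error.

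## I. Introduction

Predicting the properties of molecules and materials requires the low-lying eigenstates of a Hamiltonian whose dimension is exponential in the number of electrons. Subspace methods approach this problem by repeatedly enlarging a small search space. The Quantum Davidson method [1] does so with residual vectors. Zhang, Karim, Quiney, and Usman [2] proposed using the Jacobi-Davidson (JD) correction [3] instead, and their QJD method needed markedly fewer iterations in most of their simulations.

Two questions remain open in Ref. [2]. The first is convergence: the Newton argument given there applies only near an eigenvector, and the diagonally preconditioned method missed the ground state of water from one of the reference states tested. The second is cost: the correction is applied as a linear combination of unitaries, with no bound on the weight of the combination or on the work needed to find it. A small iteration count therefore does not yet imply a fast algorithm.

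The benchmark for a rigorous answer is set by first-quantized algorithms. Their gate counts grow as $N^{1/3}$ in the interaction picture [4,5], as $N^{1/2}$ with sum-of-squares spectral amplification [6], and as $N^{2/3}$ with the quantum fast multipole method [7]. These powers arise because the kinetic and Coulomb operators both grow with the momentum cutoff. The basis-set error is $O(1/N)$ [8], so the best of these bounds for the continuum energy of a fixed system is $\tilde O(\varepsilon^{-4/3})$.

In this work we answer both questions and remove the power of $N$. Classical plane-wave solvers precondition with the kinetic energy [9], which succeeds because the Coulomb potential is bounded relative to it [10]. We show that the *preconditioned* Coulomb operator has an efficient block encoding whose normalization is independent of the cutoff. We then arrange the many-electron correction equation so that it needs only $\tilde O(\sqrt\eta)$ uses of such encodings.

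Several ingredients come from earlier work. Tong, An, Wiebe, and Lin [11] precondition by fast inversion of a large diagonal term, but their cost still contains the normalization of the remaining potential. Encoding a preconditioned operator as a whole has been used for elliptic equations [12] and an elliptic eigenvalue problem [13]. Writing the interaction as squares of the total charge density is due, in this setting, to Dutkiewicz *et al.* [6]; we use it for the long-range part only. Squares of both signs appear in Ref. [14], and our final energy search is that of Lin and Tong [15]. To our knowledge, the cutoff-independent Coulomb encoding and the resulting gate counts are new.

Section II develops the method and its general guarantee. Section III applies it to diagonally dominant matrices, to electrons in a plane-wave basis, and to the complete-basis limit. Section IV gives a summary, and the appendices contain the Coulomb proofs. All results are analytical.

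## II. Theory and Methods

### A. The Jacobi-Davidson Method with a Fixed Target

Let $|u\rangle$ be a normalized approximate eigenvector of $H$, with $\theta=\langle u|H|u\rangle$ and residual $|r\rangle=(H-\theta)|u\rangle$. Reference [2] shifts the correction equation by $\theta$. We use a fixed target $-\sigma$ below the spectrum, a standard classical option [16]:

$$
(I-|u\rangle\langle u|)(H+\sigma)(I-|u\rangle\langle u|)|t\rangle=-|r\rangle,\qquad \langle u|t\rangle=0. \tag{1}
$$

Since $H+\sigma>0$, the solution is unique, and substitution shows that it is

$$
|t\rangle=\frac{G|u\rangle}{\langle u|G|u\rangle}-|u\rangle,\qquad G=(H+\sigma)^{-1}. \tag{2}
$$

After $n$ expansions from a reference state $|v_1\rangle$, the search space therefore lies in the span of $|v_1\rangle,G|v_1\rangle,\dots,G^n|v_1\rangle$. Two tasks remain: to apply $G$ cheaply, and to extract the ground state from this span.

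### B. Preconditioned Quantum Jacobi-Davidson Method

An *$\alpha$-encoding* of a possibly rectangular operator $X$ is a circuit that has $X/\alpha$ as the block selected by its ancilla flags. Controlled and inverse calls are allowed. The notation $\tilde O$ hides polylogarithmic factors. We use the following standard facts [17,18].

1. Normalizations multiply under products and add under sums.
2. For Hermitian $X$ and a real degree-$n$ polynomial $S$ bounded by $1/2$ on $[-1,1]$, a 1-encoding of $S(X/\alpha)$ takes $O(n)$ calls. A step function can be approximated to error $\xi$, outside a window of width $g$, with $n=O(g^{-1}\log(1/\xi))$.
3. If $X$ is Hermitian with all eigenvalues at least $g$ in magnitude, an $O(1/g)$-encoding of $X^{-1}$ takes $\tilde O(\alpha/g)$ calls. If $X\ge g$, an $O(\sqrt\alpha)$-encoding of $X^{1/2}$ takes $\tilde O(\alpha/g)$ calls.

These constructions cost a polylogarithm of the inverse error, and they amplify input errors at most polynomially. The same holds for the arithmetic below. We therefore take all encoding errors inverse-polynomially small and suppress them.

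We say that $H$ is given in *preconditioned form* if

$$
H+\sigma=M^{1/2}AM^{1/2},\qquad A=I+K+C_+^\dagger C_+-C_-^\dagger C_-, \tag{3}
$$

where $K$ is Hermitian and

$$
M\ge m>0,\qquad \|K\|+\|C_-\|\le1-\beta,\qquad 0<\beta\le1. \tag{4}
$$

We require an $O(m^{-1/2})$-encoding of $M^{-1/2}$ and $\kappa$-encodings of $K$ and $C_\pm$, with $\kappa\ge1$. A call to any of these is a *query*. No upper bound on the preconditioner $M$ is needed. Equation (4) gives $A\ge\beta$, so $H+\sigma>0$.

**Lemma 1.** *The operator $G$ has a $\lambda$-encoding with $\lambda=O(1/(\beta m))$ that uses $\tilde O(\kappa/\beta)$ queries.*

*Proof.* Inverting $A$ directly would cost $\kappa^2$. We instead invert

$$
\mathcal A=\begin{pmatrix}I+K&C_+^\dagger&C_-^\dagger\\ C_+&-I&0\\ C_-&0&I\end{pmatrix},
$$

which has an $O(\kappa)$-encoding. Let $\mathcal A_0$ be this matrix with $K$ and $C_-$ set to zero. Then

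$$
\mathcal A_0^2=\mathrm{diag}(I+C_+^\dagger C_+,\ I+C_+C_+^\dagger,\ I)\ge I,\qquad \|\mathcal A-\mathcal A_0\|\le1-\beta .
$$

Every eigenvalue of $\mathcal A$ thus has magnitude at least $\beta$. Fact 3 gives an $O(1/\beta)$-encoding of $\mathcal A^{-1}$ with $\tilde O(\kappa/\beta)$ queries. By the Schur complement formula, its upper-left block is $A^{-1}$. Finally, $G=M^{-1/2}A^{-1}M^{-1/2}$. ∎

The preconditioner affects only the cost. The operator applied is the true $G$, so an imperfect $M$ cannot steer the method to a wrong state.

### C. Extraction of the Ground State

The Rayleigh-Ritz step requires measuring a projected matrix. We replace it with a coherent polynomial filter in $G$, which selects a vector from the span found in Sec. II A. Throughout, $|v_1\rangle$ lies in an $H$-invariant subspace, such as the antisymmetric states. The ground-state energy $E_0$ and the gap refer to that subspace.

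**Theorem 1.** *Let $H$ be in preconditioned form, let $\mu\ge E_0+\sigma$ be known, and let $0<\varepsilon,\Delta\le\mu$.*

*(a) Suppose the component of $|v_1\rangle$ at energies up to $E_0+\varepsilon/4$ has norm at least $\gamma$. Then $E_0$ can be estimated to error $\varepsilon$, with probability at least $2/3$, using*

$$
\tilde O\!\left(\frac{\kappa\mu^2}{\beta^2m\,\gamma\varepsilon}\right)\ \text{queries}. \tag{5}
$$

*(b) Suppose the ground state is unique, has gap at least $\Delta$, and has overlap at least $\gamma$ in magnitude with $|v_1\rangle$. Then it can be prepared to trace distance $\xi$ at cost (5) with $\Delta$ in place of $\varepsilon$, times $\mathrm{polylog}(1/\xi)$.*

*Both algorithms call the circuit for $|v_1\rangle$ and its inverse $\tilde O(1/\gamma)$ times.*

*Proof.* An energy $E$ corresponds to the eigenvalue $x(E)=1/[\lambda(E+\sigma)]$ of $G/\lambda$. For $-\sigma<E<E'\le2\mu-\sigma$,

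$$
x(E)-x(E')\ge\frac{E'-E}{4\lambda\mu^2}. \tag{6}
$$

(a) We maintain an interval $[E_-,E_-+h]$ containing $E_0$, starting from $[1/\lambda-\sigma,\ \mu-\sigma]$. While $h>\varepsilon$, set $e_1=E_-+h/2$ and $e_2=E_-+3h/4$. By Eq. (6) and Fact 2, there is a polynomial $S$ of degree $O(\lambda\mu^2h^{-1}\log(2/\gamma))$, bounded by $1/2$, with

$$
S(x)\ge\tfrac14\ \text{ for }x\ge x(e_1),\qquad |S(x)|\le\tfrac{\gamma}{16}\ \text{ for }x\le x(e_2).
$$

If $E_0\le E_-+h/4$, then $E_0+\varepsilon/4\le e_1$, so $\|S(G/\lambda)|v_1\rangle\|\ge\gamma/4$. If $E_0\ge e_2$, this norm is at most $\gamma/16$. Amplitude estimation [19] separates these cases with $O(1/\gamma)$ applications of the filter.

A large outcome excludes $E_0\ge e_2$, and a small outcome excludes $E_0\le E_-+h/4$. Either way, we discard a quarter of the interval. There are $O(1+\log(\mu/\varepsilon))$ rounds, and majority voting makes all of them correct with the required probability. The degrees form a geometric series with sum $\tilde O(\lambda\mu^2/\varepsilon)$. Lemma 1 now gives Eq. (5).

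(b) Use (a), with failure probability at most $\xi/4$, to find $\hat E$ within $\Delta/4$ of $E_0$. Take $e_1=\hat E+\Delta/4$ and $e_2=\hat E+3\Delta/4$, and lower the rejection level of $S$ to $\gamma\xi/16$. The filtered vector has a ground-state component of norm at least $\gamma/4$ and a remainder of norm at most $\gamma\xi/16$. Amplitude amplification prepares it with $O(\gamma^{-1}\log(2/\xi))$ applications of the filter. ∎

The reference state enters only through $\gamma$ and its preparation cost, so the sample-based references of Ref. [2] can be used unchanged. When $M$ is a multiple of the identity, the task is the usual guided ground-state problem, for which the factor $1/(\gamma\varepsilon)$ is optimal in the black-box model [20]. The gain from preconditioning is that $\kappa\mu^2/(\beta^2m)$ replaces the normalization of $H$.

## III. Results and Discussions

### A. Diagonally Dominant Matrices

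Let $H$ have at most $s$ nonzero entries per row, with oracles for their positions and values. Suppose that $m=\min_i(H_{ii}+\sigma)>0$ is known and that

$$
\sum_{j\ne i}|H_{ij}|\le(1-\beta)(H_{ii}+\sigma)\quad\text{for every }i .
$$

Take $M=\mathrm{Diag}(H)+\sigma$, $C_\pm=0$, and $K=M^{-1/2}(H-\mathrm{Diag}\,H)M^{-1/2}$. The matrix $K$ is Hermitian and similar to $M^{-1}(H-\mathrm{Diag}\,H)$, whose absolute row sums are at most $1-\beta$. Hence $\|K\|\le1-\beta$.

Each entry of $K$ is computed from three entries of $H$, so the sparse encoding of Ref. [17] gives $\kappa=s$. The variational principle allows $\mu=m$. Theorem 1 then uses

$$
\tilde O\!\left(\frac{s\,m}{\beta^2\gamma\varepsilon}\right)
$$

oracle calls. Only the *smallest* shifted diagonal entry appears. Large entries, on or off the diagonal, affect only the word length of the arithmetic.

### B. Electrons in a Plane-Wave Basis

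Consider a cubic periodic cell of side $L\ge1$ and volume $\Omega=L^3$, in atomic units. It contains $\eta\ge2$ electrons and fixed nuclei at positions $R_\ell$. The nuclear charges are integers $1\le\zeta_\ell\le Z$ with $\sum_\ell\zeta_\ell=\eta$. Distinct nuclei, including periodic images, are at least $d$ apart, where $0<d\le1$. We treat $Z$ and $d$ as constants. The Hamiltonian is

$$
H_\infty=\sum_i\frac{p_i^2}{2}+\sum_{i<j}\Phi(x_i-x_j)-\sum_{i,\ell}\zeta_\ell\Phi(x_i-R_\ell)+\sum_{\ell<\ell'}\zeta_\ell\zeta_{\ell'}\Phi(R_\ell-R_{\ell'}), \tag{7}
$$

$$
\Phi(x)=\frac{4\pi}{\Omega}\sum_{k\ne0}\frac{e^{ik\cdot x}}{k^2},\qquad k\in\frac{2\pi}{L}\mathbb Z^3 .
$$

Let $P$ restrict every electron to the $N$ plane waves with $\|k\|_\infty\le k_c$, and let $H_N=PH_\infty P$. Up to the constant nuclear repulsion, this is the Hamiltonian of Refs. [4–6]. Each electron has a momentum register and a spin qubit, and $|v_1\rangle$ is antisymmetric.

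**Proposition 1.** *$H_N$ has a preconditioned form with*

$$
|\sigma|=O(\eta),\qquad m=\eta,\qquad\beta=\tfrac12,\qquad\kappa=O(\sqrt\eta),
$$

*uniformly in $N$ and $L$. The preconditioner is diagonal in the plane-wave basis. Each query takes $\eta\,\mathrm{polylog}(\eta,N,L)$ gates and qubits.*

Appendix A derives the form, and Appendix B gives the circuits.

**Theorem 2.** *Suppose $E_0(H_N)\le c_0\eta$ for a known constant $c_0$, and let $\varepsilon,\Delta\le1$. Under the hypotheses of Theorem 1(a) or (b), respectively, the ground-state energy can be estimated, or the ground state prepared, with*

$$
\tilde O\!\left(\frac{\eta^{5/2}}{\gamma\varepsilon}\right)\qquad\text{or}\qquad\tilde O\!\left(\frac{\eta^{5/2}}{\gamma\Delta}\right)
$$

*gates, plus $\tilde O(1/\gamma)$ calls to the reference circuit. The algorithm uses $\tilde O(\eta)$ qubits. The hidden factors are polylogarithmic in $\eta,N,L,1/\gamma,1/\varepsilon,1/\Delta$, and $1/\xi$.*

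*Proof.* We may take $\mu=\Theta(\eta)$. Equation (5) then gives $\tilde O(\eta^{3/2}/(\gamma\varepsilon))$ queries. Each query, together with the reflections that accompany it, costs $\tilde O(\eta)$ gates. State preparation is identical with $\Delta$ in place of $\varepsilon$. ∎

The condition on $E_0$ is the extensivity also used in Ref. [6]. It holds whenever the total energy is negative, and Appendix C proves it for every sufficiently fine basis. No quantum random-access memory is assumed.

### C. Complete-Basis Limit

Because $N$ appears only in logarithms, the basis error can be removed at polylogarithmic cost.

**Theorem 3.** *Let $|v_1\rangle$ be supported on a basis of $N_0$ plane waves and have overlap at least $\gamma$ with a ground state $|\psi\rangle$ of $H_\infty$. The ground-state energy of $H_\infty$ can be estimated to error $\varepsilon\le1$, with probability at least $2/3$, using $\tilde O(\eta^{5/2}/(\gamma\varepsilon))$ gates. If $|\psi\rangle$ is unique with gap at least $\Delta$, where $\Delta\le1$, it can be prepared to trace distance $\xi$ using $\tilde O(\eta^{5/2}/(\gamma\Delta))$ gates. The hidden factors and reference calls are as in Theorem 2, with $N_0$ in place of $N$.*

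The proof is in Appendix C. The energy estimate requires neither a gap nor a smoothness assumption.

**Table I.** Gate counts for energy estimation with $\Omega\propto\eta$ and constant overlap. Logarithmic factors are omitted, as are subpolynomial factors for Ref. [7], which uses a real-space grid. The last column fixes the system and takes $N\propto1/\varepsilon$ [8].

| Method | Finite basis | Complete-basis limit |
|---|---|---|
| Qubitization [4,5] | $(\eta^{8/3}N^{1/3}+\eta^{4/3}N^{2/3})/\varepsilon$ | $\varepsilon^{-5/3}$ |
| Interaction picture [4,5] | $\eta^{8/3}N^{1/3}/\varepsilon$ | $\varepsilon^{-4/3}$ |
| Fast multipole method [7] | $(\eta^{4/3}N^{1/3}+\eta^{1/3}N^{2/3})/\varepsilon$ | $\varepsilon^{-5/3}$ |
| Spectral amplification [6] | $(\eta^{13/6}N^{1/3}+\eta^{3/2}N^{1/2})/\varepsilon$ | $\varepsilon^{-3/2}$ |
| QJD [2] | no bound given | no bound given |
| **This work** | $\eta^{5/2}/\varepsilon$ | $\varepsilon^{-1}$ |

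Table I compares the methods. Since $N\ge\eta/2$, our bound is never worse than those of Refs. [4–6], up to logarithms. It improves on them by at least $(N/\eta)^{1/3}$. The fast multipole bound remains smaller for $N\ll\eta^{13/4}$, and ours is the smallest in the table above that threshold.

For state preparation the gain is exponential in the precision. The known basis-error bounds require $N=\mathrm{poly}(1/\xi)$, which makes each earlier gate count polynomial in $1/\xi$. The count in Theorem 3 is polylogarithmic in $1/\xi$.

## IV. Summary and Outlook

We have given a QJD method with global convergence and a complete gate count. It uses a fixed target, a block encoding of the preconditioned operator as a whole, and coherent filtering in place of the Rayleigh-Ritz step. For Coulomb systems it achieves Heisenberg scaling with polylogarithmic dependence on the basis size, which carries that scaling to the continuum.

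The results are asymptotic. The constants are large and unoptimized, and we make no claim about the system size at which the method becomes the cheapest in practice. Like the other methods in Table I, it needs a reference state with useful overlap. Natural next steps are to remove the factor $\sqrt\eta$ in $\kappa$, to treat quantum nuclei, and to compile the circuits for specific materials.

## References

[1] N. V. Tkachenko *et al.*, Quantum Sci. Technol. **9**, 035012 (2024).

[2] S. Zhang, A. Karim, H. M. Quiney, and M. Usman, arXiv:2602.01670.

[3] G. L. G. Sleijpen and H. A. van der Vorst, SIAM J. Matrix Anal. Appl. **17**, 401 (1996).

[4] R. Babbush, D. W. Berry, J. R. McClean, and H. Neven, npj Quantum Inf. **5**, 92 (2019).

[5] Y. Su, D. W. Berry, N. Wiebe, N. Rubin, and R. Babbush, PRX Quantum **2**, 040332 (2021).

[6] A. Dutkiewicz *et al.*, arXiv:2607.15358.

[7] D. W. Berry *et al.*, "Quantum simulation of electronic structure via quantum fast multipole method," arXiv:2510.07380.

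[8] D. W. Berry, A. Tikku, S. Simon, and R. Babbush, arXiv:2610.35205. That paper also reports a concurrent basis-error bound by Fang and Zhang.

[9] M. P. Teter, M. C. Payne, and D. C. Allan, Phys. Rev. B **40**, 12255 (1989).

[10] T. Kato, Trans. Am. Math. Soc. **70**, 195 (1951).

[11] Y. Tong, D. An, N. Wiebe, and L. Lin, Phys. Rev. A **104**, 032422 (2021).

[12] M. Deiml and D. Peterseim, "Quantum realization of the finite element method," arXiv:2403.19512.

[13] A. M. Childs, L. Johnston, B. Kiedrowski, M. Vempati, and J. Yu, arXiv:2604.05098.

[14] A. V. Ivanov, C. Sünderhauf, J. Kunjummen, N. S. Blunt, and R. Izsák, arXiv:2611.24885.

[15] L. Lin and Y. Tong, Quantum **4**, 372 (2020).

[16] D. R. Fokkema, G. L. G. Sleijpen, and H. A. van der Vorst, SIAM J. Sci. Comput. **20**, 94 (1998).

[17] A. Gilyén, Y. Su, G. H. Low, and N. Wiebe, STOC 2019, arXiv:1806.01838.

[18] S. Chakraborty, A. Gilyén, and S. Jeffery, ICALP 2019, arXiv:1804.01973.

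[19] G. Brassard, P. Høyer, M. Mosca, and A. Tapp, Contemp. Math. **305**, 53 (2002).

[20] R. D. Somma and R. de Wolf, arXiv:2608.24493; for the matching upper bound, S. Jeffery and F. Witteveen, arXiv:2608.24494.

[21] L. Onsager, J. Phys. Chem. **43**, 189 (1939).

[22] G. H. Low, "Hamiltonian simulation with nearly optimal dependence on spectral norm," STOC 2019.

## Appendix A: Preconditioned Form of the Coulomb Hamiltonian

All inequalities here hold on the full tensor product of the electron registers. Implied constants depend only on $Z$ and $d$. We write $W_i=1+p_i^2$ and $\mathcal W=\sum_iW_i$.

### 1. Splitting the interaction

Comparing Fourier coefficients gives $\Phi=Y+F-4\pi/\Omega$, where

$$
Y(x)=\frac{4\pi}{\Omega}\sum_k\frac{e^{ik\cdot x}}{1+k^2}=\sum_{n\in\mathbb Z^3}\frac{e^{-|x+Ln|}}{|x+Ln|}\ge0,
$$

$$
F(x)=\sum_{k\ne0}f_ke^{ik\cdot x},\qquad f_k=\frac{4\pi}{\Omega k^2(1+k^2)}>0 .
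$$

For $a\ge1$, define shell $a$ by $2^{a-1}\le\|Lk/2\pi\|_\infty<2^a$. It lies in a box of $8^{a+1}$ lattice points. On it, $|k|\ge y_a=\pi2^a/L$, and hence $f_k\le\bar f_a=4\pi/[\Omega y_a^2(1+y_a^2)]$. Since the $y_a$ form a geometric sequence,

$$
f:=\sum_{k\ne0}f_k\le\sum_a8^{a+1}\bar f_a=\frac{32}{\pi^2}\sum_a\frac{y_a}{1+y_a^2}\le\frac{128}{\pi^2}. \tag{A1}
$$

The shells with $y_a\ge y\ge1$ contribute $O(1/y)$ to this sum.

Define

$$
\rho_k=\sum_ie^{ik\cdot x_i}-\sum_\ell\zeta_\ell e^{ik\cdot R_\ell},\qquad U(x)=\sum_\ell\zeta_\ell Y(x-R_\ell).
$$

We complete the square in the $F$ terms, as in Refs. [6,21], and use neutrality for the constant term of $\Phi$. This gives

$$
H_\infty=\frac{\mathcal W-\eta}{2}+\sum_{i<j}Y(x_i-x_j)-\sum_iU(x_i)+\frac12\sum_{k\ne0}f_k\rho_k^\dagger\rho_k+E_c, \tag{A2}
$$

$$
E_c=\sum_{\ell<\ell'}\zeta_\ell\zeta_{\ell'}Y(R_\ell-R_{\ell'})-\Big(\frac f2-\frac{2\pi}{\Omega}\Big)\Big(\eta+\sum_\ell\zeta_\ell^2\Big).
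$$

By the separation assumption, $O((n+1)^2)$ nuclear sites lie at distance between $n$ and $n+1$ from any point. The sites at distance at least $d/4$ from $x$ therefore contribute $O(1)$ to $U(x)$. The same count gives $|E_c|=O(\eta)$. The constant $E_c$ only shifts the final answer, and it can be computed classically by Ewald summation.

### 2. Bounding the attraction

Choose translates $\chi_\ell$ of a fixed smooth cutoff with values in $[0,1]$, equal to 1 within $d/4$ of $R_\ell$ and vanishing beyond $d/2$. Their supports have disjoint interiors. The hydrogenic ground-state energy gives $Z/|x|\le p^2/32+8Z^2$ on $\mathbb R^3$. Applying this to each $\chi_\ell g$, for a one-electron function $g$, yields

$$
\langle g|U|g\rangle\le\frac1{32}\sum_\ell\|\nabla(\chi_\ell g)\|^2+O(1)\|g\|^2\le\frac1{16}\|\nabla g\|^2+O(1)\|g\|^2 .
$$

Thus there is a constant $b\ge1$ with

$$
U\le\frac{p^2}{16}+\frac b4. \tag{A3}
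$$

### 3. Factorization

Set $\delta=1/(16\eta)$. On the range of $P$, define

$$
D_{ij}=W_i^{-1/2}PY(x_i-x_j)PW_i^{-1/2}+\delta,\qquad D'_{i\ell}=W_i^{-1/2}PY(x_i-R_\ell)PW_i^{-1/2}+\delta .
$$

Both are at least $\delta$, because $Y\ge0$. This offset makes their square roots cheap to implement. Now define

$$
B_1=\frac1{\sqrt2}\sum_{i\ne j}|i,j\rangle\otimes D_{ij}^{1/2}W_i^{1/2},\qquad
B_2=\sum_{k\ne0}|k\rangle\otimes\sqrt{f_k/2}\,\rho_kP,
$$

$$
B_-=\sum_{i,\ell}|i,\ell\rangle\otimes\sqrt{\zeta_\ell}\,(D'_{i\ell})^{1/2}W_i^{1/2}.
$$

Then $B_2^\dagger B_2$ is the projected long-range term of Eq. (A2), and

$$
B_1^\dagger B_1=\sum_{i<j}PY(x_i-x_j)P+\frac{\delta(\eta-1)}2\mathcal W,\qquad B_-^\dagger B_-=\sum_iPU(x_i)P+\delta\eta\,\mathcal W .
$$

Substituting into Eq. (A2) gives the exact identity

$$
H_N+\sigma=M+B_1^\dagger B_1+B_2^\dagger B_2-B_-^\dagger B_-, \tag{A4}
$$

where

$$
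M=w\mathcal W+b\eta,\qquad w=\tfrac12+\tfrac12\delta(\eta+1)\in[\tfrac12,1],\qquad\sigma=(b+\tfrac12)\eta-E_c .
$$

In particular, $M\ge\eta$ and $|\sigma|=O(\eta)$. By Eq. (A3),

$$
B_-^\dagger B_-\le\frac{\mathcal W}8+\frac{b\eta}4\le\frac M4 .
$$

Take $K=0$ and $C_-=B_-M^{-1/2}$, and let $C_+$ be the column with blocks $B_1M^{-1/2}$ and $B_2M^{-1/2}$. Equations (3) and (4) then hold with $m=\eta$ and $\beta=1/2$.

## Appendix B: Block Encodings

### 1. The preconditioned singularity

The following lemma is the step that removes the power of $N$. It splits a matrix into sparse pieces of comparable entries, as in Ref. [22], but does so in three momentum scales at once.

**Lemma 2.** *The one-electron operator $X=W^{-1/2}PYPW^{-1/2}$ has an $O(1)$-encoding with $\mathrm{polylog}(N,L)$ gates.*

*Proof.* For momenta $p,q$ in the basis,

$$
X_{pq}=\frac{4\pi}{\Omega\sqrt{1+p^2}\,\big(1+|p-q|^2\big)\sqrt{1+q^2}} .
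$$

Let the *level* of $k$ be the least integer $a\ge0$ with $\|k\|_\infty\le2^a$. A momentum of level $a$ satisfies $\sqrt{1+k^2}\ge2^{a-1}$. Since $L\ge1$, all momenta of level at most $a$ fit in a box of $s_a\le64\,\Omega\,8^a$ lattice points whose side is a power of two.

Let $X^{aa'n}$ keep the entries for which $p$, $q$, and $p-q$ have levels $a$, $a'$, and $n$. These entries are at most

$$
\bar x=64\pi\,2^{-a-a'-2n}/\Omega .
$$

The nonzero entries of column $q$ lie in a box $\mathcal B_q$ of $s=s_{\min(a,n)}$ points. This box is placed around the origin if $a\le n$, and around $q$ otherwise. Likewise, the nonzero entries of row $p$ lie in a box $\mathcal B'_p$ of $s'=s_{\min(a',n)}$ points.

Hadamard gates, reversible arithmetic, and one controlled rotation implement the two isometries

$$
|q\rangle\mapsto\frac1{\sqrt s}\sum_{p\in\mathcal B_q}|p,q\rangle\Big(z_{pq}|0\rangle+\sqrt{1-z_{pq}^2}\,|1\rangle\Big),\qquad
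|p\rangle\mapsto\frac1{\sqrt{s'}}\sum_{q\in\mathcal B'_p}|p,q\rangle|0\rangle,
$$

where $z_{pq}=X^{aa'n}_{pq}/\bar x$. The registers are wide enough that no addition wraps around. The inner product of the two images is $X^{aa'n}_{pq}/(\bar x\sqrt{ss'})$. The first circuit followed by the inverse of the second therefore encodes $X^{aa'n}$ with normalization

$$
\bar x\sqrt{ss'}\le2^{12}\pi\,2^{-2n}g_{an}\,g_{a'n},\qquad g_{an}=2^{-a+\frac32\min(a,n)} .
$$

The volume has canceled. Moreover,

$$
\sum_{a\ge0}g_{an}=\sum_{a\le n}2^{a/2}+2^{3n/2}\sum_{a>n}2^{-a}\le5\cdot2^{n/2}.
$$

The sum of all pieces thus has normalization at most $25\cdot2^{12}\pi\sum_{n\ge0}2^{-n}=O(1)$. There are $O(\log^3(N+1))$ pieces, each with a circuit of polylogarithmic size. ∎

### 2. The square roots

The pair interaction conserves $p_i+p_j$. To encode $D_{ij}-\delta$, we add $p_i$ into register $j$, apply Lemma 2 to register $i$, and subtract the new $p_i$ from register $j$. We flag the result as a failure if $p_j$ leaves the basis. For the nuclei,

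$$
D'_{i\ell}=e^{-ip_i\cdot R_\ell}(X+\delta)e^{ip_i\cdot R_\ell}.
$$

By Fact 3, both $D_{ij}^{1/2}$ and $(X+\delta)^{1/2}$ have $O(1)$-encodings with $\tilde O(1/\delta)=\tilde O(\eta)$ gates. Electron indices and nuclear positions are loaded once, outside these circuits.

### 3. Selecting an electron

The operator $J=\sum_i|i\rangle\otimes W_i^{1/2}M^{-1/2}$ has a $\sqrt2$-encoding, because $\mathcal W\le2M$. To build it, take $\eta$ ancilla qubits and visit them in order. If no earlier qubit is set, rotate qubit $i$ so that it is set with probability

$$
\frac{W_i}{2M-\sum_{j<i}W_j}.
$$

The product of these conditional probabilities telescopes, so index $i$ has amplitude $\sqrt{W_i/2M}$. The outcome with no qubit set is flagged as a failure. The angles are computed from the momenta using a running sum and are then uncomputed. Including conversion of the index to binary, this takes $\tilde O(\eta)$ gates.

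Computing $M$ and rotating one qubit also gives an $\eta^{-1/2}$-encoding of $M^{-1/2}$ with $\tilde O(\eta)$ gates.

### 4. Assembly

For $B_1M^{-1/2}$, apply $J$, prepare a uniform superposition over $j$, and flag $j=i$ as a failure. Swap electrons $i$ and $j$ into work registers, apply $D_{ij}^{1/2}$, and swap them back. The superposition over $j$ contributes a normalization $\sqrt\eta$, and the other steps contribute $O(1)$.

For $B_-M^{-1/2}$, apply $J$ and prepare $\sum_\ell\sqrt{\zeta_\ell/\eta}\,|\ell\rangle$. Swap in electron $i$, load $R_\ell$, and apply $(X+\delta)^{1/2}$ between the two translation phases. Then unload and swap back. The normalization is again $O(\sqrt\eta)$.

For $B_2M^{-1/2}$, use nested boxes as in Ref. [4]. Select shell $a$ with amplitude proportional to $(8^{a+1}\bar f_a)^{1/2}$ and prepare a uniform superposition over its box. Accept with amplitude $(f_k/\bar f_a)^{1/2}$ if $k$ lies in the shell, and erase $a$ using $k$. By Eq. (A1), this is an $O(1)$-encoding of $\sum_k\sqrt{f_k}\,|k\rangle$. Dropping the shells with $y_a\ge y$ changes $B_2^\dagger B_2$ by $O(\eta^2/y)$, so logarithmically many shells suffice.

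Given $k$, the operator $\rho_k$ is a linear combination of momentum shifts and phases with total weight $2\eta$, acting on suitably widened registers. Multiplying by $M^{-1/2}$ gives normalization $O(\eta\cdot\eta^{-1/2})=O(\sqrt\eta)$.

Each of these three circuits consists of a constant number of stages, each with $\tilde O(\eta)$ gates. This completes the proof of Proposition 1. ∎

## Appendix C: The Continuum Limit

Let $T=\sum_ip_i^2/2$ and $V=H_\infty-T$. Let $E_\infty$ be the ground-state energy of $H_\infty$ on antisymmetric states. Sharper convergence rates at fixed system size are proved in Ref. [8]. We need only a crude rate whose dependence on $\eta$ is explicit and which is uniform in $L$.

### 1. Extensivity

Equations (A2) and (A3) give $E_\infty\ge-O(\eta)$. For an upper bound, place $\zeta_\ell$ electrons in fixed, smooth, orthonormal radial orbitals supported within $d/4$ of each $R_\ell$, and form their Slater determinant.

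The kinetic and intra-atomic energies are $O(1)$ per atom, since $|\Phi(x)|\le1/|x|+O(1)$ for $|x|\le1/2$. Exchange between different atoms vanishes because their supports are disjoint.

Away from its singularities, $\nabla^2\Phi=4\pi/\Omega$. The average of $\Phi(x-y)$ over the sphere $|y-R_\ell|=r$ is therefore $\Phi(x-R_\ell)+2\pi r^2/(3\Omega)$ when $x$ lies in another atom. Hence each neutral radial atom produces a constant potential across every other atom. Those atoms are also neutral, so the interatomic energy is zero. Thus $|E_\infty|=O(\eta)$, with a constant computable from $Z$ and $d$.

### 2. Basis error

We follow Kato's argument [10]. For $\nu\ge1$, the cube $\|k\|_\infty\le2^n\nu$ contains $O(\Omega8^n\nu^3)$ lattice points. Summing over $n\ge0$ gives

$$
\Omega^{-1}\sum_k(\nu^2+k^2)^{-2}=O(1/\nu).
$$

Parseval's identity then gives $\|Y\|_{L^2}=O(1)$. The Cauchy-Schwarz inequality gives $\|g\|_\infty\le O(\nu^{-1/2})\|(\nu^2+p^2)g\|$ for a one-electron function $g$.

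Apply these bounds to each interaction with the other coordinates held fixed. The interactions have total weight $O(\eta^2)$, and $|\Phi-Y|=O(1)$. For a many-electron function $\phi$, we obtain

$$
\|V\phi\|\le O(\eta^2\nu^{-1/2})\big(\|T\phi\|+\nu^2\|\phi\|\big).
$$

Choosing $\nu$ to be a large multiple of $\eta^4$ yields

$$
\|V\phi\|\le\tfrac12\|T\phi\|+O(\eta^8)\|\phi\| . \tag{C1}
$$

By the Kato-Rellich theorem, $H_\infty$ is self-adjoint on the domain of $T$ and has compact resolvent. For a normalized ground state $\psi$, the equation $T\psi=E_\infty\psi-V\psi$ and Eq. (C1) give $\|T\psi\|=O(\eta^8)$.

Let $Q=I-P$. On its range $T\ge k_c^2/2$, so $\|Q\psi\|=O(\eta^8/k_c^2)$. Equation (C1) also gives $\|(H_\infty-E_\infty)Q\psi\|=O(\eta^8)$. The eigenvalue equation then implies

$$
\langle P\psi|(H_\infty-E_\infty)|P\psi\rangle=\langle Q\psi|(H_\infty-E_\infty)|Q\psi\rangle=O(\eta^{16}/k_c^2).
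$$

Fix $0<\tau\le1$. Take $k_c$ to be a sufficiently large multiple of $\eta^8/\sqrt\tau$, enlarged if necessary so that $P|v_1\rangle=|v_1\rangle$. The state $|\psi'\rangle=P|\psi\rangle/\|P\psi\|$ then satisfies

$$
E_\infty\le E_0(H_N)\le\langle\psi'|H_N|\psi'\rangle\le E_\infty+\tau,\qquad|\langle v_1|\psi'\rangle|\ge\gamma . \tag{C2}
$$

In particular, $E_0(H_N)=O(\eta)$, as Theorem 2 requires. The basis size obeys $\log N=O(\log(\eta LN_0/\tau))$.

### 3. Proof of Theorem 3

For the energy, take $\tau=\gamma^2\varepsilon/32$. Let $\Pi$ project onto the eigenvalues of $H_N$ up to $E_0(H_N)+\varepsilon/8$. By Eq. (C2) and Markov's inequality,

$$
\|(I-\Pi)\psi'\|^2\le8\tau/\varepsilon=\gamma^2/4 .
$$

Hence $\|\Pi v_1\|\ge\gamma/2$. Theorem 2, with precision $\varepsilon/2$ and overlap $\gamma/2$, estimates $E_\infty$ to error $\varepsilon/2+\tau\le\varepsilon$.

For the state, take $\tau=\gamma^2\xi^2\Delta/16$ with $\xi\le1$. By the min-max principle, the second eigenvalue of $H_N$ is at least $E_\infty+\Delta$, so $H_N$ has gap at least $\Delta/2$. Its ground state $\psi_N$ has energy at most $E_\infty+\tau$, which forces

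$$
1-|\langle\psi|\psi_N\rangle|^2\le\tau/\Delta=\gamma^2\xi^2/16 .
$$

Thus $\psi_N$ is within trace distance $\xi/4$ of $\psi$ and has overlap at least $\gamma/2$ with $|v_1\rangle$. Theorem 2 prepares it to trace distance $\xi/2$.

In both cases, $\log N$ is logarithmic in the stated parameters, which gives the claimed gate counts. ∎
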